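# Sharp Restricted Isometry Bounds for Subsampled Bounded Orthonormal Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

The restricted isometry property asks that a measurement matrix nearly preserve the length of every sparse vector. It underlies sparse recovery from randomly sampled Fourier coefficients, but the number of samples it requires has been an open question since 2006. For $s$-sparse vectors in dimension $d$, order $s\log^2 s\log d$ samples were known to suffice for every bounded orthonormal system, while order $s\log s\log(d/s)$ can be necessary. We close this gap by proving that order $\varepsilon^{-2}s\log(2s)\log(ed/s)$ samples give distortion $\varepsilon$, and that every factor is needed for the Walsh–Hadamard system. Our approach combines a restricted strong convexity inequality, whose tolerance is absorbed by an $\ell_1$ constraint, with a warm-started pathwise approximation. The same argument determines the restricted isometry constant of Pauli measurements on low-rank matrices. As an application, we show that non-convex completion of a well-conditioned positive semidefinite matrix has no spurious local minima at a sampling rate linear in the rank.

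## 1 Introduction

A matrix is a restricted isometry of order $s$ if it changes the squared length of each $s$-sparse vector by a factor of at most $1\pm\varepsilon$. This guarantees stable recovery of all sparse signals by $\ell_1$ minimization. Gaussian matrices achieve it with order $s\log(ed/s)$ rows, but few instruments take Gaussian measurements. In magnetic resonance imaging, function approximation and quantum tomography, one instead observes randomly chosen coefficients in a fixed orthonormal system. The question is how many are needed.

For constant $\varepsilon$, Candès and Tao (2006) proved that order $s\log^6d$ suffice. Rudelson and Vershynin (2008) reduced this to four logarithmic factors, and Cheraghchi, Guruswami and Velingker (2013) obtained $s\log^3s\log d$. Bourgain (2014) reached $s\log s\log^2d$. The best bound known to us is $s\log^2s\log d$, due to Haviv and Regev (2016) and extended by Brugiapaglia et al. (2021). It also carries logarithmic losses in $1/\varepsilon$. In the other direction, Błasiok et al. (2019) showed that the Walsh–Hadamard system requires order $s\log s\log(d/s)$ rows for a wide range of $s$. For rank-$r$ matrices under Pauli measurements, Liu (2011) proved the upper bound $rd\log^6d$.

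Our starting point is the analysis of penalized illness-death models by Reeder, Lu and Haneuse (2023). Adapting Loh and Wainwright (2015), they use scalar concentration bounds to establish empirical curvature only up to a tolerance proportional to $\|\nu\|_1^2$. An $\ell_1$ side constraint then absorbs the tolerance. A sparse unit vector supplies such a constraint automatically, so the same plan applies to restricted isometries. However, their tolerance has order $\sqrt{\log(dn)/n}$, which would require a sample size $n$ quadratic in $s$.

To obtain the optimal tolerance, we use a proof device that resembles their computational strategy. Following Wang, Liu and Zhang (2014), they solve a sequence of increasingly fine problems, starting each at the previous solution. We approximate the worst-case signal in a similar way, so that all scales share one budget instead of each paying for its own.

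We make three contributions. First, we prove a general curvature inequality, and deduce restricted isometry bounds for bounded orthonormal systems and Pauli measurements. Second, we prove matching lower bounds, including the dependence on $\varepsilon$. Third, we apply the inequality to the stationary points of a non-convex matrix completion objective.

Several other ingredients have precedents. Bourgain (2014) and Haviv and Regev (2016) also work with an additive $\ell_1$ error and decompose measurements by magnitude. Encoding a function by the updates of a learning algorithm goes back to Littlestone and Warmuth (1986) and Zhang (2002). Telescoping a convex functional across scales is central to generic chaining (Talagrand, 2021; Guédon et al., 2008; van Handel, 2018). Changes of measure were combined with chaining by Audibert and Bousquet (2007) and Asadi, Abbe and Verdú (2018).

## 2 Subsampled Measurement Framework

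Throughout, $c$ and $C$ denote positive universal constants that may change between occurrences.

### 2.1 Measurement Model Specification

In the *vector model*, $a_1,\dots,a_n\in\mathbb C^d$ are i.i.d., with $\|a_i\|_\infty\le K$ and $\mathbb E|a_i^{\mathsf T}x|^2=\|x\|_2^2$ for all $x$. These conditions force $K\ge1$. Uniformly sampled rows of an unnormalized Fourier or Walsh–Hadamard matrix have $K=1$. For $1\le s\le d$, the restricted isometry constant is
$$\delta=\sup_{\|x\|_0\le s,\ \|x\|_2=1}\Big|\frac1n\sum_{i=1}^n|a_i^{\mathsf T}x|^2-1\Big|.$$

In the *Pauli model*, $d=2^q\ge2$, and $A_1,\dots,A_n$ are drawn independently and uniformly from the $d^2$ Pauli matrices on $q$ qubits. Then $d\,\mathbb E\operatorname{tr}(A_iW)^2=\|W\|_F^2$ for Hermitian $W$. For $1\le r\le d$, set
$$\delta=\sup_{W=W^*,\ \operatorname{rank}W\le r,\ \|W\|_F=1}\Big|\frac dn\sum_{i=1}^n\operatorname{tr}(A_iW)^2-1\Big|.$$

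### 2.2 Curvature with a Tolerance Term

To treat both models together, let $X_1,\dots,X_n$ be independent, not necessarily identically distributed. For $f$ in a class $\mathcal F$ of real functions, write
$$P_nf^2=\frac1n\sum_if(X_i)^2,\qquad Pf^2=\mathbb E\,P_nf^2.$$
We seek the smallest $\sigma$ for which
$$|P_nf^2-Pf^2|\le\varepsilon\max(Pf^2,\sigma^2)\quad\text{for all }f\in\mathcal F.\tag{1}$$
For $f(b)=b^{\mathsf T}\nu/\|\nu\|_1$, this is two-sided restricted strong convexity with tolerance $\varepsilon\sigma^2\|\nu\|_1^2$. Sparse vectors satisfy $\|\nu\|_1^2\le s\|\nu\|_2^2$, so $\sigma^2$ of order $1/s$ is enough.

## 3 Pathwise Approximation

### 3.1 A Coordinatewise Smooth Potential

We say that $T\subset[-1,1]^n$ has *budget* $H$ if there are maps $\Phi:\mathbb R^n\to\mathbb R$ and $y:\mathbb R^n\to\mathbb R^n$ with $\Phi(0)\le0$ such that
$$\Phi(u+te_i)\le\Phi(u)+t\,y_i(u)+t^2/2\quad\text{for all }u,t,i,\tag{2}$$
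$$\langle u,z\rangle-\Phi(u)\le H\quad\text{for all }u\text{ and all }z\in T.\tag{3}$$
For smooth $\Phi$ and $y=\nabla\Phi$, condition (2) only bounds the diagonal entries of the Hessian. In our main examples, $\Phi$ is a log-partition function and $H$ bounds a relative entropy.

### 3.2 Refining the Approximation via Warm Starts

Fix $z\in T$ and $\sigma\in(0,1]$, and define
$$c_k=2^{-k},\qquad\eta_k=c_k/16,\qquad\theta_k=\sigma^2\,16^{-k}.$$
Starting at $u=0$, run the following stages for $k=0,1,2,\dots$

1. Form $V=\{i:|z_i-y_i(u)|>\eta_k\}$.
2. If $|V|\le\theta_kn$, record the symbol "stop" and set $y^k=y(u)$. Begin stage $k+1$ at the current $u$.
3. Otherwise, draw $i$ uniformly from $V$ and record $(i,\pm)$, using the sign of $z_i-y_i(u)$. Replace $u$ by $u\pm\eta_ke_i$ and return to step 1.

Let $N_k$ be the number of updates in stage $k$, and let $R_k$ be the record through the end of that stage. The record $R_k$ determines $y^0,\dots,y^k$ without further knowledge of $z$.

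The quantity $\langle u,z\rangle-\Phi(u)$ is initially nonnegative and never exceeds $H$. By (2), each update in stage $k$ increases it by at least $\eta_k^2/2$. Hence every stage ends, and
$$\sum_kN_kc_k^2\le512H.\tag{4}$$
Restarting each stage at zero would give this bound only for each term separately. The bound on the sum is what saves a logarithm.

## 4 Theoretical Results

We impose two assumptions on $\mathcal F$. We also take $\mathcal F$ to be pointwise separable, as it is in all our examples, so that suprema are measurable.

**Assumption 1 (Bounded Measurements).** *Every $f\in\mathcal F$ takes values in $[-1,1]$, and $0\in\mathcal F$.*

No sub-Gaussian condition relative to $Pf^2$ is imposed. Such a condition would exclude Fourier measurements, which can be large on a rare event and zero elsewhere.

**Assumption 2 (Bounded Budget).** *There is $H\ge1$ such that, for every realization of the data, $\{(f(X_i))_{i\le n}:f\in\mathcal F\}$ has budget $H$.*

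The maps $\Phi$ and $y$ may depend on the data. Lemma C.1 verifies this assumption under an $\ell_1$ or trace-norm constraint.

**Theorem 1.** *Under Assumptions 1 and 2, let $\sigma\in(0,1]$ and $\gamma^2=H\log(e/\sigma)/n$. Then*
$$\mathbb E\sup_{f\in\mathcal F:\ Pf^2\le\sigma^2}|P_nf^2-Pf^2|\le C(\sigma\gamma+\gamma^2).$$
*For $\varepsilon\in(0,1]$ and $t>0$, inequality (1) holds with probability at least $1-e^{-t}$ whenever*
$$n\ge C\varepsilon^{-2}\sigma^{-2}\{H\log(e/\sigma)+t\}.$$

The first consequence concerns regression designs with bounded covariates.

**Corollary 1.** *Let $b_1,\dots,b_n\in[-1,1]^d$ be independent. Set $\widehat\Sigma=n^{-1}\sum_ib_ib_i^{\mathsf T}$ and $\Sigma=\mathbb E\widehat\Sigma$. With probability at least $1-e^{-t}$, every $\nu\in\mathbb R^d$ satisfies*
$$|\nu^{\mathsf T}(\widehat\Sigma-\Sigma)\nu|\le\tfrac12\nu^{\mathsf T}\Sigma\nu+C\,\frac{\log(2d)\log(2n)+t}{n}\,\|\nu\|_1^2.$$

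To state the restricted isometry bounds, define the following quantities.

| Model | $m_0$ | $m_*$ |
|---|---|---|
| Vector | $K^2s$ | $K^2s\,\log(2K^2s)\,\log(ed/s)$ |
| Pauli | $rd$ | $rd\,\log d\,\log(ed/r)$ |

**Theorem 2.** *In either model,*
$$\mathbb E\delta\le C\big(\sqrt{m_*/n}+m_*/n\big).$$
*If $\varepsilon\in(0,1]$ and $n\ge C\varepsilon^{-2}(m_*+m_0t)$, then $\delta\le\varepsilon$ with probability at least $1-e^{-t}$.*

**Theorem 3.** *Consider either the Walsh–Hadamard system with $d=2^q$ and $2\le s\le d/2$, or the Pauli model with $1\le r\le d/2$. For every $n$,*
$$\mathbb E\delta\ge c\min\big(1,\sqrt{m_*/n}\big).$$

In these two cases, $\mathbb E\delta$ therefore has exact order $\sqrt{m_*/n}$ for all $n\ge m_*$. In particular, for bounded $K$ and small $\varepsilon$, the worst-case number of samples needed for expected distortion $\varepsilon$ is
$$\Theta\big(\varepsilon^{-2}s\log(2s)\log(ed/s)\big).$$
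The proofs are in Appendix A.

## 5 Application: Non-Convex Matrix Completion

The original purpose of a tolerance term is to control the stationary points of a non-convex objective. We now use Theorem 1 for that purpose.

Let $M\in\mathbb R^{d\times d}$, $d\ge2$, be positive semidefinite of rank $r$. Write its nonzero eigenvalues as $\lambda_1\ge\dots\ge\lambda_r$, and set $\kappa=\lambda_1/\lambda_r$. Suppose each row of its $d\times r$ orthonormal eigenvector matrix has squared length at most $\mu r/d$.

We observe $M_{ij}$ when $\omega_{ij}=1$. The variables $\omega_{ij}=\omega_{ji}$, $i\le j$, are independent Bernoulli$(p)$. For $Y\in\mathbb R^{d\times r}$ with rows $Y_i$, consider
$$Q(Y)=\frac1{2p}\sum_{i,j}\omega_{ij}(YY^{\mathsf T}-M)_{ij}^2+\tau\sum_i(\|Y_i\|_2-\alpha)_+^4,$$
where $\alpha^2=\mu r\lambda_1/d$ and $\tau=10^{-4}\lambda_r/\alpha^2$.

Ge, Lee and Ma (2016) and Ge, Jin and Zheng (2017) showed that objectives of this form have no spurious local minima when $pd/\log d$ exceeds a polynomial in $\mu$, $r$ and $\kappa$. The best condition known to us, due to Chen and Li (2019), is quadratic in $\mu r$.

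**Theorem 4.** *Suppose $p\ge C\mu r\kappa^{3/2}(\log d)/d$. With probability at least $1-d^{-3}$, every $Y$ with $\nabla Q(Y)=0$ and $\nabla^2Q(Y)\succeq0$ satisfies $YY^{\mathsf T}=M$.*

For bounded $\kappa$, this has the order $\mu r(\log d)/d$ of the lower bound for matrix completion of Candès and Tao (2010). The proof, in Appendix B, uses a localized counterpart of the max-norm bounds of Foygel and Srebro (2011). A bound on the row lengths plays the role of the side constraint.

## 6 Discussion

Curvature up to an $\ell_1$ tolerance is enough to give the optimal restricted isometry bound for bounded orthonormal systems. The logarithm separating the earlier bounds came from paying for each magnitude scale separately, and inequality (4) removes that cost.

Our lower bound uses the many subspaces of $\mathbb F_2^q$. It settles the worst case over systems, but a particular system may need fewer samples. Theorem 2 improves the upper bound for the Fourier matrix of prime order, and leaves open whether order $s\log d$ suffices there. We also make no optimality claim for the factor $K$ inside the logarithm, or for the power of $\kappa$ in Theorem 4.

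## References

Asadi, A., Abbe, E. and Verdú, S. (2018). Chaining mutual information and tightening generalization bounds. *NeurIPS*.

Audibert, J.-Y. and Bousquet, O. (2007). Combining PAC-Bayesian and generic chaining bounds. *JMLR* 8.

Błasiok, J., Lopatto, P., Luh, K., Marcinek, J. and Rao, S. (2019). An improved lower bound for sparse reconstruction from subsampled Hadamard matrices. *FOCS*.

Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities*. Oxford.

Bourgain, J. (2014). An improved estimate in the restricted isometry problem. *Geometric Aspects of Functional Analysis*.

Brugiapaglia, S., Dirksen, S., Jung, H. C. and Rauhut, H. (2021). Sparse recovery in bounded Riesz systems with applications to numerical methods for PDEs. *Appl. Comput. Harmon. Anal.* 53.

Candès, E. and Tao, T. (2006). Near-optimal signal recovery from random projections. *IEEE Trans. Inform. Theory* 52.

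Candès, E. and Tao, T. (2010). The power of convex relaxation. *IEEE Trans. Inform. Theory* 56.

Chen, J. and Li, X. (2019). Model-free nonconvex matrix completion. *JMLR* 20.

Cheraghchi, M., Guruswami, V. and Velingker, A. (2013). Restricted isometry of Fourier matrices and list decodability of random linear codes. *SIAM J. Comput.* 42.

Foygel, R. and Srebro, N. (2011). Concentration-based guarantees for low-rank matrix reconstruction. *COLT*.

Ge, R., Jin, C. and Zheng, Y. (2017). No spurious local minima in nonconvex low rank problems. *ICML*.

Ge, R., Lee, J. and Ma, T. (2016). Matrix completion has no spurious local minimum. *NeurIPS*.

Guédon, O., Mendelson, S., Pajor, A. and Tomczak-Jaegermann, N. (2008). Majorizing measures and proportional subsets of bounded orthonormal systems. *Rev. Mat. Iberoam.* 24.

Haviv, I. and Regev, O. (2016). The restricted isometry property of subsampled Fourier matrices. *SODA*.

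Littlestone, N. and Warmuth, M. (1986). Relating data compression and learnability. Technical report.

Liu, Y.-K. (2011). Universal low-rank matrix recovery from Pauli measurements. *NeurIPS*.

Loh, P.-L. and Wainwright, M. (2015). Regularized M-estimators with nonconvexity. *JMLR* 16.

Massart, P. (2000). About the constants in Talagrand's concentration inequalities for empirical processes. *Ann. Probab.* 28.

Reeder, H. T., Lu, J. and Haneuse, S. (2023). Penalized estimation of frailty-based illness-death models for semi-competing risks. *Biometrics* 79.

Rudelson, M. and Vershynin, R. (2008). On sparse reconstruction from Fourier and Gaussian measurements. *Comm. Pure Appl. Math.* 61.

Talagrand, M. (2021). *Upper and Lower Bounds for Stochastic Processes*, 2nd ed. Springer.

van Handel, R. (2018). Chaining, interpolation, and convexity. *J. Eur. Math. Soc.* 20.

Wang, Z., Liu, H. and Zhang, T. (2014). Optimal computational and statistical rates of convergence for sparse nonconvex learning problems. *Ann. Statist.* 42.

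Zhang, T. (2002). Covering number bounds of certain regularized linear function classes. *JMLR* 2.

## Appendix Introduction

Appendix A proves the results of Section 4, and Appendix B proves Theorem 4. Appendix C contains the supporting lemmas, including the central estimate, Lemma C.3.

Let $\xi_1,\dots,\xi_n$ be independent uniform signs, independent of the data. For a class of functions $g$ with values in $[0,1]$, put $\Gamma=\sup_g|\sum_i\{g(X_i)-\mathbb Eg(X_i)\}|$. We use five standard facts. The first three are in Boucheron, Lugosi and Massart (2013).

**(F1) Symmetrization.**
$$\tfrac12\mathbb E\sup_g\Big|\sum_i\xi_i\{g(X_i)-\mathbb Eg(X_i)\}\Big|\le\mathbb E\Gamma\le2\,\mathbb E\sup_g\Big|\sum_i\xi_ig(X_i)\Big|.$$

**(F2) Contraction.** If $T$ is bounded and $\varphi$ is $b$-Lipschitz with $\varphi(0)=0$, then $\mathbb E\sup_{z\in T}\sum_i\xi_i\varphi(z_i)\le b\,\mathbb E\sup_{z\in T}\sum_i\xi_iz_i$.

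**(F3) Bounded differences.** Suppose a function $F$ of $m$ signs changes by at most $2b$ when one sign changes. Then $\Pr(F-\mathbb EF\ge b\sqrt m\,t)\le e^{-t^2/2}$.

**(F4) Talagrand's inequality** (Massart, 2000). If $\sum_i\operatorname{Var}g(X_i)\le v$ for all $g$, then $\Gamma\le C(\mathbb E\Gamma+\sqrt{vt}+t)$ with probability at least $1-e^{-t}$.

**(F5) Minoration for signs** (Talagrand, 2021, Chapter 6). If a finite set $T\subset[-1,1]^n$ has pairwise Euclidean distances at least $a$, then $\mathbb E\max_{z\in T}\sum_i\xi_iz_i\ge c\min(a\sqrt{\log|T|},a^2)$.

## A Proofs of Main Results

**Proof of Theorem 1.** Enlarge $\mathcal F$ to $\{af:f\in\mathcal F,\ 0\le a\le1\}$. Both assumptions persist, since $0\in\mathcal F$ and (3) is a convex condition on $z$. Let $Z$ be the supremum in the theorem, taken over the enlarged class.

Given the data, every $f$ with $Pf^2\le\sigma^2$ has $P_nf^2\le\widehat\sigma^2:=\min(1,\sigma^2+Z)$. Also $\log(e/\widehat\sigma)\le\log(e/\sigma)$. By (F1), Lemma C.3 and Jensen's inequality,
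$$\mathbb EZ\le C\gamma\sqrt{\sigma^2+\mathbb EZ}.$$
Solving gives $\mathbb EZ\le C(\sigma\gamma+\gamma^2)$.

For the same functions, $\sum_i\operatorname{Var}\{f(X_i)^2\}\le n\sigma^2$. Put $\gamma_t^2=\gamma^2+t/n$. By (F4), $Z\le C(\sigma\gamma_t+\gamma_t^2)$ with probability at least $1-e^{-t}$. The sample size condition makes this at most $\varepsilon\sigma^2$, which proves (1) when $Pf^2\le\sigma^2$. For any other $f$, apply this bound to $\sigma f/\sqrt{Pf^2}$. ∎

**Proof of Corollary 1.** Apply Lemma C.1 with $A_i=\operatorname{diag}(b_i)$ and $S=1$. The class $\{b\mapsto b^{\mathsf T}\nu:\|\nu\|_1\le1\}$ then has budget $H=\log(2+4d)$.

Take $\sigma^2=C\{H\log(2n)+t\}/n$ with $C$ large. If $\sigma>1$, the claim is trivial. Otherwise $\log(e/\sigma)\le2\log(2n)$, and Theorem 1 applies with $\varepsilon=1/2$. Homogeneity in $\nu$ completes the proof. ∎

**Proof of Theorem 2.** In the vector model, let $x$ be an $s$-sparse unit vector, and put $v=(\operatorname{Re}x,\operatorname{Im}x)$. Then $\|v\|_2=1$ and $\|v\|_1\le\sqrt{2s}$. Each of $\operatorname{Re}(a_i^{\mathsf T}x)$ and $\operatorname{Im}(a_i^{\mathsf T}x)$ has the form $b_i^{\mathsf T}v$ with $\|b_i\|_\infty\le K$.

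For each part, consider the functions $f=b^{\mathsf T}v/(K\sqrt{2s})$, together with zero. Lemma C.1 applies to diagonal matrices with $D=2d$ and $S=2s$, giving $H=\log(2+4d/s)$. Moreover $Pf^2\le\sigma^2:=1/(2K^2s)$.

Thus $\delta$ is at most $\sigma^{-2}$ times the sum of two suprema controlled by Theorem 1. Since $\sigma^{-2}H\log(e/\sigma)\le Cm_*$, the expectation bound follows. For the probability bound, apply Theorem 1 to each part with $\varepsilon/2$ and $t+\log2$.

In the Pauli model, take $f(A)=\operatorname{tr}(AW)/\sqrt r$, together with zero. Lemma C.1 gives $H=\log(2+4d/r)$, and $Pf^2\le\sigma^2:=1/(rd)$. Again $\sigma^{-2}H\log(e/\sigma)\le Cm_*$, and Theorem 1 gives both claims. ∎

**Proof of Theorem 3.** Round $s$ or $r$ down to a power of two, $2^k$. This can only decrease $\delta$, and it changes $m_*$ by at most a constant factor. Write $X_i$ for the label of the $i$th measurement.

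*Step 1: Construct test signals.* For the Walsh–Hadamard system we use subspace indicators, as in Błasiok et al. (2019). Let $V\subset\mathbb F_2^q$ be a subspace of dimension $k$. The unit vector $\mathbf 1_V/\sqrt s$ has measurement $\sqrt s\,\mathbf 1_{V^\perp}(X_i)$. Let $\mathcal W$ be the family of all such $V^\perp$. Counting graphs of linear maps gives $|\mathcal W|\ge2^{k(q-k)}$.

In the Pauli model, label the measurements by $\mathbb F_2^{2q}$. Let $\mathcal W$ be the family of subspaces of dimension $h=q-k$ whose matrices commute. Counting ordered bases gives
$$|\mathcal W|=\prod_{j=0}^{h-1}\frac{2^{2q-j}-2^j}{2^h-2^j}\ge\prod_{j=0}^{h-1}2^{2q-j-h}\ge2^{hq/2}.$$
For $W\in\mathcal W$, assign arbitrary signs to the matrices in a basis. They generate a group whose average $\Pi_W$ is a projector of rank $r$. We have $\operatorname{tr}(A\Pi_W)=\pm r$ for $A\in W$, and zero otherwise. The test signal is $\Pi_W/\sqrt r$. For any pair $W,W'$, the signs can be made to agree on $W\cap W'$ by extending a common signed basis of the intersection.

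In both models, $\log|\mathcal W|\ge cm_*/m_0$, and the following hold.

- Each $W\in\mathcal W$ has probability $1/m_0$, and $m_0\mathbf 1_W$ is the squared measurement of an admissible unit signal.
- For $W\ne W'$, the function $m_0\mathbf 1_{W\triangle W'}$ is the squared measurement of a signal of at most twice the sparsity or rank. Its squared norm is $m_0\Pr(X_1\in W\triangle W')\ge1$, because $|W\cap W'|\le|W|/2$.

*Step 2: Large samples.* Let $n\ge n_0:=\lceil Cm_*\rceil$, with $C$ large. By Theorem 2, with probability at least $1/2$ the restricted isometry constant at twice the sparsity or rank is at most $1/2$. On that event, the vectors $(\mathbf 1_W(X_i))_{i\le n}$ have pairwise squared distances at least $n/(2m_0)$. By (F5),
$$\mathbb E_\xi\max_W\sum_i\xi_i\mathbf 1_W(X_i)\ge c\sqrt{nm_*}/m_0.$$
Off that event, the left side is nonnegative. Centering each indicator by the common value $1/m_0$ does not change this expectation. Hence (F1) gives
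$$\mathbb E\delta\ge\frac{m_0}{2n}\,\mathbb E\max_W\sum_i\xi_i\mathbf 1_W(X_i)\ge c\sqrt{m_*/n}.$$

*Step 3: Small samples.* An empirical mean is the average of its leave-one-out means. By convexity, $\mathbb E\delta$ is therefore nonincreasing in $n$. For $n<n_0$ it is at least $c\sqrt{m_*/n_0}$, which is bounded below by a universal constant. ∎

## B Proof for Matrix Completion

**Proof of Theorem 4.** Write $\|Z\|_\Omega^2=p^{-1}\sum_{i,j}\omega_{ij}Z_{ij}^2$. Given $Y$, choose the factor $U$ of $M=UU^{\mathsf T}$ closest to $Y$ in Frobenius norm. Its rows have length at most $\alpha$. Put
$$\Delta=Y-U,\qquad D=\Delta\Delta^{\mathsf T},\qquad E=YY^{\mathsf T}-M=U\Delta^{\mathsf T}+\Delta U^{\mathsf T}+D.$$
Lemma 6 of Ge, Jin and Zheng (2017) states that
$$\|D\|_F^2\le2\|E\|_F^2,\qquad\|E\|_F^2\ge2(\sqrt2-1)\lambda_r\|\Delta\|_F^2.\tag{B.1}$$
Since $Q$ is invariant under right multiplication by orthogonal matrices, we may rotate $Y$ so that $U$ is one fixed, nonrandom factor.

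*Step 1: Stationary points obey a side constraint.* We have $M_{ij}^2\le\alpha^4$ and $\sum_jM_{ij}^2\le\lambda_1\alpha^2$. By Bernstein's inequality, with probability at least $1-d^{-5}$, every row satisfies
$$p^{-1}\sum_j\omega_{ij}M_{ij}^2\le2\lambda_1\alpha^2+C\alpha^4(\log d)/p\le3\lambda_1\alpha^2.$$
Let $w=(\|Y_i\|_2-\alpha)_+$. At a stationary point, differentiating along a rescaling of row $i$ gives
$$4\tau w^3\|Y_i\|_2=\frac2p\sum_j\omega_{ij}\big(M_{ij}-\langle Y_i,Y_j\rangle\big)\langle Y_i,Y_j\rangle\le\frac1{2p}\sum_j\omega_{ij}M_{ij}^2.$$
Thus $w^4\le10^4\kappa\alpha^4$, and
$$\max_i\|\Delta_i\|_2\le\beta:=12\kappa^{1/4}\alpha.\tag{B.2}$$

*Step 2: Curvature with a tolerance.* Let $\mathcal K$ be the compact convex set of pairs $x=(B,S)$, where $B\in\mathbb R^{d\times r}$ has rows of length at most one, $S\succeq0$, and $S_{ii}\le1$. Define
$$z(x)=\frac13\Big(\frac{UB^{\mathsf T}+BU^{\mathsf T}}\beta+S\Big),\qquad\Psi(x)=\|B\|_F^2+\operatorname{tr}S-\log\det(I+S).$$
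On $\mathcal K$ we have $|z_{ij}|\le1$ and $\Psi\ge0$. For every $i,j$, the second derivative of $\Psi$ in a direction $x'=(B',S')$ satisfies
$$2\|B'\|_F^2+\|(I+S)^{-1/2}S'(I+S)^{-1/2}\|_F^2\ge2\|B'\|_F^2+\tfrac14(S'_{ij})^2\ge z_{ij}(x')^2.\tag{B.3}$$
The first inequality uses $(I+S)_{ii}\le2$. The second follows from $3|z_{ij}(x')|\le2\|B'\|_F+|S'_{ij}|$ and Cauchy–Schwarz.

Index the $n=d(d+1)/2$ independent observations by pairs $e=(i,j)$ with $i\le j$. Put $f_e(x)=\omega_ez_e(x)$, divided by $\sqrt2$ when $i=j$. Then $\sum_ef_e(x)^2=(p/2)\|z(x)\|_\Omega^2$. Define
$$\Phi(u)=\max_{x\in\mathcal K}\Big\{\sum_eu_ef_e(x)-\Psi(x)\Big\},$$
and let $x_u$ be a maximizer. By optimality and (B.3), the expression in braces is at most $\Phi(u)-\tfrac12\{f_e(x)-f_e(x_u)\}^2$ for each $e$. This gives (2) with $y_e(u)=f_e(x_u)$. Also $\Phi(0)=0$, and (3) holds on $\{\Psi\le H\}$, so this class has budget $H$.

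For each power of two $H\in[2,4d]$, apply Theorem 1 with $\varepsilon=0.1$, $t=6\log d$ and $n\sigma^2=CH\log d$. If $\sigma>1$, the resulting bound below is trivial. With probability at least $1-2d^{-5}$, for all these $H$ and all $x$ with $\Psi(x)\le H$,
$$\big|\|z(x)\|_\Omega^2-\|z(x)\|_F^2\big|\le0.1\|z(x)\|_F^2+CH(\log d)/p.$$

Now let $\Delta\ne0$ satisfy (B.2). Put $h=\max_i\|\Delta_i\|_2$, $B=\Delta/h$ and $S=(h/\beta)BB^{\mathsf T}$. Then
$$E=3\beta h\,z(B,S),\qquad D=3\beta h\,z(0,S).$$
At both arguments, $\Psi$ is at most $2\|B\|_F^2$, a number in $[2,2d]$. We can therefore choose $H\le4\|B\|_F^2$. The rescaled tolerance is at most $C\beta^2(\log d)\|\Delta\|_F^2/p$. The condition on $p$ then gives
$$\big|\|Z\|_\Omega^2-\|Z\|_F^2\big|\le0.1\|Z\|_F^2+0.05\lambda_r\|\Delta\|_F^2,\qquad Z\in\{E,D\}.\tag{B.4}$$

*Step 3: Apply the second-order condition.* Let $g(t)=Q(Y-t\Delta)$. The hypotheses give $g''(0)+4g'(0)\ge0$. The residual along this line is $E-t(E+D)+t^2D$. The loss therefore contributes $\|D\|_\Omega^2-3\|E\|_\Omega^2$ to $g''(0)+4g'(0)$.

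For the penalty, only rows with $\rho=\|Y_i\|_2>\alpha$ contribute. Put $w=\rho-\alpha$ and $b=\langle Y_i,\Delta_i\rangle/\rho$. Let $a$ be the length of the component of $\Delta_i$ orthogonal to $Y_i$. Then $|b-\rho|\le\alpha$, $a\le\alpha$ and $a^2+b^2=\|\Delta_i\|_2^2$. The row contributes
$$\tau w^2(12b^2+4a^2w/\rho-16wb).$$
If $\rho\ge10\alpha$, the bracket is at most $-1.08\rho^2+0.04\rho^2<0$. Otherwise $w<9\alpha$ and $b\ge0$, so the contribution is at most $1296\tau\alpha^2\|\Delta_i\|_2^2\le0.13\lambda_r\|\Delta_i\|_2^2$.

Combining these bounds with (B.4) and (B.1),
$$0\le1.1\|D\|_F^2-2.7\|E\|_F^2+0.33\lambda_r\|\Delta\|_F^2\le-0.08\lambda_r\|\Delta\|_F^2.$$
Hence $\Delta=0$. The total failure probability is at most $3d^{-5}\le d^{-3}$. ∎

## C Technical Lemmas

The three lemmas have the following roles.

- Lemma C.1 bounds the budget under a trace-norm constraint.
- Lemma C.2 controls one magnitude scale on a fixed set of observations.
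- Lemma C.3 combines the scales using the path of Section 3.2.

**Lemma C.1.** *Let $A_1,\dots,A_n$ be Hermitian $D\times D$ matrices of operator norm at most one, and let $1\le S\le D$. Consider the vectors $(\operatorname{tr}A_iW)_{i\le n}$, where $W$ is Hermitian with trace norm at most one and $\|W\|_F^2\le1/S$. This set has budget $\log(2+4D/S)$.*

*Proof.* The vectors lie in $[-1,1]^n$. Put $\widetilde A_i=A_i\oplus(-A_i)$ and $G=\sum_iu_i\widetilde A_i$, and define
$$\Phi(u)=\log\frac{\operatorname{tr}e^G}{2D},\qquad y_i(u)=\frac{\operatorname{tr}(e^G\widetilde A_i)}{\operatorname{tr}e^G}.$$
The Golden–Thompson inequality gives $\operatorname{tr}e^{G+t\widetilde A_i}\le\operatorname{tr}(e^Ge^{t\widetilde A_i})$. Divided by $\operatorname{tr}e^G$, the right side is the moment generating function of a variable in $[-1,1]$ with mean $y_i(u)$. Hoeffding's lemma gives (2).

Let $W$ have eigenvalues $w_j$ and orthonormal eigenvectors $v_j$. Put $g_j=v_j^*(\sum_iu_iA_i)v_j$, and define a probability vector on $2D$ points by
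$$\pi_{j,\pm}=\max(\pm w_j,0)+(1-\|w\|_1)/(2D).$$
The Gibbs variational inequality gives
$$\sum_iu_i\operatorname{tr}(A_iW)=\sum_{j,\pm}\pi_{j,\pm}(\pm g_j)\le\sum_{j,\pm}\pi_{j,\pm}\log(2D\pi_{j,\pm})+\log\frac{\sum_{j,\pm}e^{\pm g_j}}{2D}.$$
By Jensen's inequality, the last term is at most $\Phi(u)$. The first term is at most $\log(2D\sum\pi_{j,\pm}^2)\le\log(2+4D/S)$. This proves (3). ∎

**Lemma C.2.** *Let $T$ have budget $H$, and let $\varphi:\mathbb R\to[0,b^2]$ be $2b$-Lipschitz with $\varphi(0)=0$. For fixed $A\subset\{1,\dots,n\}$, put $F(A)=\sup_{z\in T}\sum_{i\in A}\xi_i\varphi(z_i)$. Then $\mathbb EF(A)\le b\sqrt{8H|A|}$, and*
$$F(A)\le b\sqrt{|A|}\,\big\{\sqrt{8H}+b\,G(A)\big\},$$
*where $G(A)\ge0$ is a function of $\xi$ with $\mathbb Ee^{G(A)^2/4}\le2$.*

*Proof.* For empty $A$, take $G=0$. Otherwise let $\xi_A$ equal $\xi$ on $A$ and zero elsewhere. Applying (2) one coordinate at a time gives $\mathbb E\Phi(t\xi_A)\le t^2|A|/2$, since each linear term has mean zero. By (3),
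$$\mathbb E\sup_{z\in T}\langle\xi_A,z\rangle\le\inf_{t>0}(H/t+t|A|/2)=\sqrt{2H|A|}.$$
The expectation bound follows from (F2).

Set $G(A)=\{F(A)-\mathbb EF(A)\}_+/(b^2\sqrt{|A|})$. By (F3), $\Pr(G\ge t)\le e^{-t^2/2}$. Therefore
$$\mathbb Ee^{G^2/4}\le1+\int_0^\infty(t/2)e^{-t^2/4}\,dt=2.\qquad∎$$

**Lemma C.3.** *Suppose $0\in T$, the set $T$ has budget $H\ge1$, and $\sum_iz_i^2\le\sigma^2n$ on $T$, where $\sigma\in(0,1]$. Then*
$$\mathbb E\sup_{z\in T}\Big|\sum_i\xi_iz_i^2\Big|\le C\sigma\sqrt{nH\log(e/\sigma)}.$$

*Proof.* We may take $T$ to be closed. Since $0\in T$ and $\xi$ is symmetric, dropping the absolute value costs at most a factor of two. For each $\xi$, choose a maximizer $z=z(\xi)$ and run the routine of Section 3.2 on it. Expectations below include the routine's random choices.

Put $L=\log(e/\sigma)$ and $k_0=\lceil\log_2(1/\sigma)\rceil\le2L$. End the routine at a fixed stage $k_1\ge k_0$ with $\theta_{k_1}n<1$. Then $\|z-y^{k_1}\|_\infty\le\eta_{k_1}$.

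*Step 1: Separate the magnitude scales.* Define $\varphi_k(t)=\min(t^2,c_k^2)-\min(t^2,c_{k+1}^2)$. For $|t|\le1$,
$$t^2=\min(t^2,c_{k_0}^2)+\sum_{k<k_0}\varphi_k(t).$$
Since $c_{k_0}\le\sigma$, Lemma C.2 bounds the expected contribution of the first term by $\sigma\sqrt{8Hn}$.

Each $\varphi_k$ meets the conditions of Lemma C.2 with $b=c_k$, and vanishes when $|t|\le c_k/2$. Write $F_k$ and $G_k$ for the corresponding quantities.

*Step 2: Locate the large coordinates.* Define
$$A_k=\{i:|y_i^k|>c_k/4\},\qquad B_l=\{i:|y_i^l-y_i^{l-1}|>3\eta_l\}\quad(l\ge1).$$
The vector $y^l$ is within $\eta_l$ of $z$ outside at most $\theta_ln$ coordinates. Since $\eta_l+\eta_{l-1}=3\eta_l$,
$$|B_l|\le(\theta_l+\theta_{l-1})n=17\sigma^2\,16^{-l}n.\tag{C.1}$$
All but at most $\theta_kn$ indices in $A_k$ satisfy $|z_i|>c_k/8$. Summing geometric series gives
$$\sum_{k<k_0}c_k^2|A_k|\le\tfrac43\sigma^2n+\tfrac43\cdot64\sum_iz_i^2\le87\sigma^2n.\tag{C.2}$$

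If $i$ belongs to none of $B_{k+1},\dots,B_{k_1}$, then
$$|z_i-y_i^k|\le\eta_{k_1}+3\sum_{l=k+1}^{k_1}\eta_l\le3\eta_k<c_k/4.$$
Consequently, every $i$ with $\varphi_k(z_i)\ne0$ lies in $A_k\cup B_{k+1}\cup\dots\cup B_{k_1}$. Make this union disjoint by setting
$$E_{k,k}=A_k,\qquad E_{k,l}=B_l\setminus(A_k\cup B_{k+1}\cup\dots\cup B_{l-1})\quad(l>k).$$
Then
$$\sum_i\xi_i\varphi_k(z_i)\le\sum_{l=k}^{k_1}F_k(E_{k,l}).\tag{C.3}$$
Each set $E_{k,l}$ is determined by the record $R_l$.

*Step 3: Account for the dependence of these sets on the signs.* Give the symbol "stop" probability $1/2$, and each of the $2n$ update symbols probability $1/(4n)$. Let $\pi(R)$ be the product of these probabilities along a record $R$. The possible values of $R_l$ end at their $(l+1)$th stop, so none is a prefix of another. Hence $\sum_R\pi(R)\le1$.

An update in stage $j$ is drawn uniformly from more than $\theta_jn$ choices. Therefore
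$$\Pr(R_l=R\mid\xi)\le\prod_{j\le l}(\theta_jn)^{-N_j}=\pi(R)e^{I_l},$$
where
$$I_l=(l+1)\log2+\sum_{j\le l}N_j\log(4/\theta_j)$$
is a function of $R$. Applying Lemma C.2 for each fixed $R$ gives
$$\mathbb E\exp\{G_k(E_{k,l})^2/4-I_l\}\le\sum_R\pi(R)\,\mathbb E_\xi\,e^{G_k(E_{k,l}(R))^2/4}\le2.$$
By Jensen's inequality and $I_l\ge\log2$,
$$\mathbb E\,G_k(E_{k,l})^2\le8\,\mathbb EI_l.\tag{C.4}$$

*Step 4: Sum the terms with $l=k$.* We have $\log(4/\theta_j)\le3(L+j)$, which is at most $9L$ for $j<k_0$. Exchanging the order of summation and using (4),
$$\sum_{k<k_0}c_k^2I_k\le2+9L\sum_jN_j\sum_{k\ge j}c_k^2=2+12L\sum_jN_jc_j^2\le CHL.$$
Lemma C.2, Cauchy–Schwarz, (C.2) and (C.4) now give
$$\mathbb E\sum_{k<k_0}F_k(A_k)\le\sqrt{87\sigma^2n}\,\Big(16Hk_0+16\,\mathbb E\sum_{k<k_0}c_k^2I_k\Big)^{1/2}\le C\sigma\sqrt{nHL}.$$

*Step 5: Sum the terms with $l>k$.* By (4), $\sum_{j\le l}N_j\le512H\,4^l$. Thus $I_l\le CHL(l+1)4^l$. Lemma C.2, (C.1) and (C.4) yield
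$$\mathbb EF_k(E_{k,l})\le C\,2^{-k}\,2^{-l}\sqrt{l+1}\;\sigma\sqrt{nHL}.$$
The coefficients are summable over $k$ and $l$. Combining this with Step 1, (C.3) and Step 4 proves the lemma. ∎
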